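\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\Md}{\mathfrak M}
\newcommand{\ee}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\newcommand{\QED}{{\bf QED}}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Polynomials in free semicircular variables\\ are functions of one free generator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be the von Neumann algebra generated by free semicircular elements $x_1,\dots,x_n$, $n\ge2$, and let $P$ be a non-constant selfadjoint polynomial. We show that $M$ has another system of free semicircular generators $y_1,\dots,y_n$ such that $P(x_1,\dots,x_n)$ is a function of $y_1$. If $P$ is not a composition, the algebra generated by $P(x_1,\dots,x_n)$ is therefore freely complemented, and the distribution is a complete invariant of such polynomials under the automorphisms of $M$. In particular the free commutator $i(x_1x_2-x_2x_1)$ is a free generator, and an automorphism carries it to the anti-commutator. The proof uses trace-preserving flows which fix $P(x_1,\dots,x_n)$. Their existence comes from an invertibility theorem for the gradient of $P$.
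\end{abstract}

\section{Introduction and presentation of the results}

This paper determines how a polynomial in free semicircular variables sits inside the von Neumann algebra which these variables generate.

Nica and Speicher \cite{NS} found the distribution of the commutator of two free variables, which was the next case after Voiculescu's sum and product. Several of their results exhibit freeness in places where it is not apparent. For free, even, selfadjoint $a,b$ without kernel, the two factors in the polar decomposition of $ab$ are free (\cite{NS}, Proposition 1.18). For semicircular $a,b$, a rotation of the generators turns $ab+ba$ into a difference of two free elements (\cite{NS}, Example 1.5.2).

Today the distribution of any selfadjoint polynomial in free variables can be computed \cite{BMS}. The distribution describes the abelian algebra generated by the polynomial, but not its position in the ambient algebra. The simplest possible position is that of a free factor. So one may ask whether there is always a change of free generators after which the polynomial depends on only one of them.

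In operator algebraic terms, this asks whether certain abelian subalgebras of a free group factor are \emph{freely complemented}. Questions of this kind go back to Popa \cite{P}; see \cite{BP,BDH} for their history. Positive answers have been obtained for small perturbations of a generator, by free transport \cite{GS,J}, and for algebras assembled from corners of the generators \cite{BDH}. Recently Shlyakhtenko \cite{S2} proved that the group commutator of two free Haar unitaries is freely complemented. His proof uses explicit automorphisms which fix that word. No such formulas are available for a general polynomial. We treat all polynomials here, with no smallness assumption.

\hd{1.1 Notations.} We fix $n\geq 2$ and a free family $x=(x_1,\dots,x_n)$ of standard semicircular elements. We put $M=W^*(x_1,\dots,x_n)$ and denote the trace by $\tau$. The algebra of non-commutative polynomials in $n$ selfadjoint indeterminates is denoted by $F$. A non-constant $P\in F$ is \emph{composite} if $P=h(Q)$ with $Q\in F$, $h\in\C[t]$ and $\deg h\ge2$.

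\hd{1.2 Theorem.} {\it Let $P\in F$ be selfadjoint and non-constant. There exist free standard semicircular elements $y_1,\dots,y_n$ which generate $M$, and a bounded Borel function $f$, such that
\[
P(x_1,\dots,x_n)=f(y_1).
\]
If $P$ is not composite, then $f$ can be chosen strictly increasing, so that}
\begin{equation}
M=W^*(P(x))*W^*(y_2,\dots,y_n).
\end{equation}

\hd{1.3 Corollary.} {\it Let $P,Q\in F$ be selfadjoint, non-constant and non-composite. Then $P(x)$ and $Q(x)$ have the same distribution if and only if an automorphism of $M$ maps $P(x)$ to $Q(x)$.}

\hd{1.4 Application (commutator and anti-commutator).} Take $n=2$ and $c=i(x_1x_2-x_2x_1)$. The leading part of a composite quadratic polynomial is the square of a linear form, so $c$ is not composite. Hence there is a semicircular element $y$, free from $c$, with
\[
W^*(x_1,x_2)=W^*(c)*W^*(y).
\]
By \cite{NS}, Proposition 1.10, $c$ has the same distribution as $x_1x_2+x_2x_1$, which is not composite either. Corollary 1.3 shows that this equality of distributions is induced by an automorphism of $W^*(x_1,x_2)$.

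\hd{1.5 Corollary.} {\it Let $P\in F$ be selfadjoint and non-constant, and put $A=W^*(P(x))$.

1) The relative commutant $A'\cap M$ is abelian and freely complemented. It is conjugate to $W^*(x_1)$ by an automorphism of $M$.

2) $A$ is freely complemented if and only if it is maximal abelian. In that case $M*_AM\cong L(\mathbb F_{2n-1})$.}

\hd{1.6 Remarks.} 1) The generators $y_j$ come from a Baire category argument and are not explicit. The semicircular assumption is used throughout, and we make no claim for free variables with arbitrary distributions.

2) The free group factors were recently shown to be isomorphic by OpenAI \cite{O}; see also \cite{S3}. We do not use that theorem, but Section 6 owes its main idea to this work: a perturbation which is small on the generators can move a long word by a large amount. Our Baire argument follows \cite{S2}. The use of trace-preserving vector fields to construct automorphisms goes back to Voiculescu \cite{V2}.

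\medskip
The paper is organized as follows. Section 2 sets up smooth elements and their flows. In Section 3 we prove that the gradient of a non-composite polynomial is invertible away from finitely many spectral values. In Section 4 we deduce that each of our flows can be approximated by automorphisms which act on $P(x)$ by unitary conjugation. Section 5 uses this to split off $P(x)$ after infinitely many free variables have been added. Section 6 removes the added variables, and Section 7 concludes the proofs.

\section{Preliminaries}

Inner products are linear in the first variable, and $\dist$ refers to $\|\cdot\|_2$. Automorphisms converge in the pointwise $\|\cdot\|_2$ topology, which is Polish. To \emph{fix} a subalgebra means to fix it pointwise. An automorphism of a free factor is always extended by the identity on the other free factor.

\hd{2.1 Smooth elements.} We identify $L^2(M)$ with the full Fock space, with vacuum $\Omega$ and orthonormal basis $(U_w)$ indexed by words. Then $x_j=\ell_j+\ell_j^*$, where the $\ell_j$ are the left creation operators. The free difference quotients \cite{V1} satisfy
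\[
\partial_jU_w=\sum_{w=w'jw''}U_{w'}\otimes U_{w''},\qquad \sum_j\partial_j^*\partial_j=N,
\]
where $N$ is the degree operator. On tensors, $N$ denotes the total degree.

An element of $L^2(M)$ or $L^2(M\bar\otimes M^{op})$ is \emph{smooth} if it lies in the domain of every power of $N$. By the Haagerup--Bo\.zejko inequality \cite{Bo}, a homogeneous element of degree $k$ has $\|y\|\le(k+1)\|y\|_2$. The same expansion in creation and annihilation operators gives the constant $(k+1)(l+1)$ for tensors of bidegree $(k,l)$. So smoothness means that polynomials of degree $k$ approximate the element in operator norm with error $O(k^{-m})$, for every $m$.

Consequently the smooth elements form $*$-algebras. They are preserved by $\partial_j$ and $\partial_j^*$, and by inversion (truncate a Neumann series). They include all $C^\infty$ functions of commuting selfadjoint polynomials.

Multiplication by a polynomial $Z$ of degree at most $k$ changes degrees by at most $k$. Grouping the degrees into intervals of length $k$, we get, for $d\ge1$ and $m\ge0$,
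\begin{equation}\label{band}
\|(1+N/d)^m(Z\Xi)\|_2\le 3(1+2k/d)^m\,\|Z\|\,\|(1+N/d)^m\Xi\|_2 .
\end{equation}
The same holds for $\Xi Z$. Hence multiplication by a fixed smooth element is bounded for these norms, uniformly in $d$. All of this applies to any finite semicircular family.

\hd{2.2 Derivations.} Let $\B$ be the algebra of smooth elements of $M\bar\otimes M^{op}$. We write $(b\otimes c)\#y=byc$ and $(b\otimes c)^\dagger=c^*\otimes b^*$. The map $\dagger$ is antilinear and multiplicative, and commutes with $*$. Its fixed points are called \emph{real}.

A \emph{smooth derivation} is a map $\delta(y)=\sum_j(\partial_jy)\eta_j$ with coefficients $\eta_j\in\B$. It is real if its coefficients are. For $\Gamma\in\B$ we write $\delta\Gamma$ for the derivation $y\mapsto\delta(y)\Gamma$. For $K\in\B$ we put $\ad_K(y)=(y\otimes1-1\otimes y)K$, which is real if $K^\dagger=-K$.

The \emph{divergence} of $\delta$ is the smooth element $\dv\delta=(\sum_j\partial_j^*(\eta_j^*))^*$. It is selfadjoint if $\delta$ is real, and
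\begin{equation}\label{div}
\tau(y\dv\delta)=(\tau\otimes\tau)(\delta y),\qquad
\|\dv\delta\|_2^2\le\sum_j\|(N+1)^{1/2}\eta_j\|_2^2 .
\end{equation}
Applying the first identity to $byc$ gives Voiculescu's formula
\begin{equation}\label{voi}
\dv\big(\delta(b\otimes c)\big)=c\,(\dv\delta)\,b-c\,(\tau\otimes\id)(\delta b)-(\id\otimes\tau)(\delta c)\,b .
\end{equation}
We write $\delta_k\to\delta$ if the coefficients and the divergences converge in $L^2$.

Let $s$ be a standard semicircular element free from $M$, and put $M_s=M*W^*(s)$. For $\Gamma\in\B$ the element $\Gamma\#s=\partial_s^*\Gamma$ is smooth, and $\|\Gamma\#s\|_2=\|\Gamma\|_2$. To a real smooth derivation $\delta$ we associate the derivation $V$ of the smooth elements of $M_s$ given by
\begin{equation}
Vy=\delta(y)\#s\quad(y\in M),\qquad Vs=-\dv\delta .
\end{equation}

\hd{2.3 Proposition.} {\it The operator $V$ is essentially skew-adjoint on the polynomials, and the unitaries $e^{tV}$ are automorphisms of $M_s$. If $\delta_k\to\delta$, then $e^{tV_k}\to e^{tV}$, uniformly for bounded $t$.}

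We call $e^{tV}$ the \emph{flow} of $\delta$.

\hd{Proof.} Extend $\delta$ by $\delta(s)=0$. We claim that
\begin{equation}\label{form}
V=\partial_s^*\delta-\delta^*\partial_s .
\end{equation}
By approximation we may assume that the coefficients are polynomials. By \eqref{voi}, $\delta^*(b\otimes c)=b(\dv\delta)c-(\id\otimes\tau)(\delta b)c-b(\tau\otimes\id)(\delta c)$, and similarly for $\partial_s^*$. The leading terms in \eqref{form} give $Vy$. The other terms cancel, because the coefficients of $\delta$ do not involve $s$, so that $(\partial_s\otimes\id)\delta=(\id\otimes\delta)\partial_s$ and $(\id\otimes\partial_s)\delta=(\delta\otimes\id)\partial_s$.

By \eqref{form} and \eqref{band}, $V$ is skew-symmetric and $\|Vy\|_2\le C\|(N+1)y\|_2$. Write $x_0=s$. The chain rule says that
\[
\partial_i(Vy)=(V\otimes1+1\otimes V)\partial_iy+\sum_{j=0}^n(\partial_jy)\,\partial_i(Vx_j).
\]
The first operator on the right is skew-symmetric, and the elements $\partial_i(Vx_j)$ are bounded. Hence $|\mathrm{Re}\ip{Vy}{Ny}|\le C\ip{Ny}{y}$. Nelson's commutator theorem (\cite{RS}, Theorem X.37) now gives essential skew-adjointness. If $\delta_k\to\delta$, then $V_k\to V$ on the core of polynomials, and so the unitary groups converge.

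If the coefficients of $\delta$ are polynomials, then $V$ raises degrees by a bounded amount. By the norm estimates above, $\sum_m t^mV^my/m!$ converges in operator norm for every polynomial $y$, with a radius independent of $y$. Leibniz' rule shows that $e^{tV}$ is then an automorphism. The general case follows by truncating the coefficients and passing to the limit. \QED

\section{The gradient of a non-composite polynomial}

From here to the end of Section 6, $P$ is selfadjoint, non-constant and non-composite. We put $a=P(x)$ and $A=W^*(a)$, and denote the distribution of $a$ by $\mu$. We also put
\[
a_1=a\otimes1,\qquad a_2=1\otimes a,\qquad T=\sum_j(\partial_jP)(\partial_jP)^*\in\B .
\]

\hd{3.1 Theorem.} {\it There is a finite set $\Sigma\subset\R$ with the following properties.

i) $\mu$ has no atoms, and has a smooth density on $\R\setminus\Sigma$.

ii) If $\phi\ge0$ is continuous on $\R$ and has no zero in $\Sigma$, then $T+\phi(a_1)\phi(a_2)$ is invertible.}

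\medskip
We shall study the eigenvectors of $a$ in representations of the Toeplitz algebra $\T=C^*(\ell_1,\dots,\ell_n)$. They turn out to be finitely correlated, in the sense of \cite{BJKW}.

\hd{3.2 Algebraic facts.} A $d\times d$ matrix over $F$ is \emph{full} if it does not factor through a smaller size. For such a matrix $L$, let $\Md(L)$ be the left module $F^{1\times d}/F^{1\times d}L$. Homomorphisms from $\Md(L)$ to a module $\KK$ correspond to vectors $\Psi\in\KK^d$ with $L\Psi=0$. Put $\Md_\lambda=\Md(P-\lambda)$. We use three known results.

\smallskip
(A) (Cohn \cite{C}, Chapters 0 and 3.) The modules $\Md(L)$ with $L$ full are called \emph{torsion modules}. They form an abelian category, with the usual kernels and cokernels, in which every object has finite length. A block triangular matrix is full if and only if its diagonal blocks are. Two full matrices define isomorphic modules if and only if they are stably associated. For non-constant $q\in F$, the object $\Md(q)$ is simple if and only if $q$ is not a product of two non-constant polynomials.

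(B) (Vol\v ci\v c \cite{Vo}.) As $P$ is not composite, $P-\lambda$ is a product of two non-constant polynomials for only finitely many $\lambda$.

(C) (Makar-Limanov \cite{ML}.) The two-sided ideal generated by a non-constant element of $F$ is proper.

\smallskip
The endomorphism ring of a simple object is a division algebra of countable dimension over $\C$, hence is $\C$. Moreover,
\begin{equation}\label{noniso}
\Md_\lambda\not\cong\Md_{\lambda'}\qquad\text{for }\lambda\ne\lambda'.
\end{equation}
Indeed, the ring $R=F/F(P-\lambda)F$ is non-zero by (C), and $R\otimes_F\Md_\lambda=R$, whereas $R\otimes_F\Md_{\lambda'}=0$.

For a tuple $B=(B_1,\dots,B_n)$ of $d\times d$ matrices, put $B\ell=\sum B_j\otimes\ell_j$, $B\ell^*=\sum B_j\otimes\ell_j^*$, and
\begin{equation}\label{fact}
L_B=1+\sum_jB_j^2-\sum_jB_jx_j=(1-B\ell^*)(1-B\ell).
\end{equation}
Let $r(B)$ be the spectral radius of the map $Z\mapsto\sum B_jZB_j^*$. The tuple is \emph{irreducible} if the $B_j$ have no common non-trivial invariant subspace. For a non-zero irreducible tuple, $r(B)$ is a simple eigenvalue of this map and of its adjoint, with positive definite eigenvectors \cite{EH}.

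\hd{3.3 Lemma.} {\it There is a finite set $\Sigma\subset\R$ which satisfies 3.1.i and has the following property. For real $\lambda\notin\Sigma$, the object $\Md_\lambda$ is simple, and it is isomorphic to $\Md(L_B)$ for an irreducible tuple $B$ with $r(B)\le1$.}

\hd{Proof.} Higman's linearization gives a pencil $L_z=K_0(z)-\sum K_jx_j$ with the following properties. The matrix $K_0$ is affine in $z$, the pencil arises from $\mathrm{diag}(P-z,1,\dots,1)$ by elementary operations over $F$, and $(L_z^{-1})_{11}=(a-z)^{-1}$ for $\mathrm{Im}\,z>0$.

For such $z$ consider the matrix-valued vector $Y=L_z^{-1}\Omega$. Decompose it according to the last letter, as $Y=G\Omega+\sum_jY_j\otimes e_j$. The equation $L_zY=\Omega$ becomes
\[
Y_j=YK_jG,\qquad \Big(K_0-\sum_jK_jGK_j\Big)G=1 .
\]
So $G$ is invertible. With $B_j=GK_j$ we have $GL_z=L_B$, and the coefficient of the word $j_1\cdots j_k$ in $Y$ is $B_{j_1}\cdots B_{j_k}G$. Square summability gives $r(B)<1$.

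Conversely, any solution $G$ of the quadratic equation with $r(B)<1$ produces a square summable solution of $L_zY=\Omega$, so it equals $G(z)$. The holomorphic function $G(z)$ therefore has a semialgebraic graph, and its entries are algebraic functions. Thus $G$ continues analytically across $\R$ minus a finite set. Since $\mu$ has no atoms \cite{SS}, the entry $G_{11}$ gives 3.1.i.

At the points $\lambda$ where $G$ continues, the quadratic equation persists. Hence $\Md_\lambda\cong\Md(L_B)$ with $r(B)\le1$. By (B) we may enlarge the finite set so that $\Md_\lambda$ is simple. Put $B$ in block triangular form with irreducible diagonal blocks. Then $L_B$ is block triangular, and this filters $\Md_\lambda$ by torsion modules. Exactly one subquotient is non-zero, and we keep the corresponding block. \QED

\medskip
Let $\Theta(b)=\sum_j\ell_jb\ell_j^*$ for $b\in\T$, and write $\ell_w$ for the product of the $\ell_j$ along a word $w$.

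\hd{3.4 Lemma.} {\it Let $\pi$ be a representation of $\T$ on $\KK$ in which $a$ has an eigenvalue $\lambda\notin\Sigma$.

1) There is a $\Theta$-invariant state $\varphi$ which is a finite sum of vector functionals of $\pi$, and whose values $\varphi(\ell_w^*)$ determine $\lambda$.

2) $\pi$ has an irreducible subrepresentation.

3) If $\pi$ is irreducible, then the eigenspace $E_\lambda$ is finite-dimensional. Moreover, the map $q\otimes\psi\mapsto q(x)\psi$ is injective on $\{q\in F:\deg q<\deg P\}\otimes E_\lambda$.}

\hd{Proof.} Take $B$ from Lemma 3.3, so that $E_\lambda$ is identified with $\ker L_B\subset\KK^d$. If $r(B)<1$, both factors in \eqref{fact} are invertible. So $r(B)=1$, and after a similarity we may assume $\sum B_jB_j^*=1$.

Call $\Psi\in\KK^d$ a \emph{$B$-vector} if $B\ell\,\Psi=\Psi$. In that case $\ell_j^*\Psi=B_j\Psi$. Let $L_B\Psi=0$ and put $\Phi=(1-B\ell)\Psi$. Then $\Phi$ is fixed by the contraction $B\ell^*$, hence by its adjoint. This says that $\Phi$ is a $B^*$-vector, where $B^*=(B_1^*,\dots,B_n^*)$. So there is a non-zero $B$-vector or a non-zero $B^*$-vector. Since $L_{B^*}=L_B^*$ and $P-\lambda$ is selfadjoint, (A) gives $\Md(L_{B^*})\cong\Md_\lambda$. For 1) and 2) we may therefore assume that there is a $B$-vector $\Psi\ne0$.

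1) Choose $W>0$ with $\sum B_j^*WB_j=W$. Put $\varphi(b)=\ip{(W\otimes b)\Psi}{\Psi}$, with $\Psi$ scaled so that $\varphi(1)=1$. Then $\varphi\circ\Theta=\varphi$. If $H$ is the Gram matrix of the components of $\Psi$, then
\[
\varphi(\ell_{j_1}^*\cdots\ell_{j_k}^*)=\mathrm{Tr}(HWB_{j_k}\cdots B_{j_1}).
\]
These values determine the non-zero functional $q\mapsto\mathrm{Tr}(HWq(B))$ on $F$. By Burnside's theorem, the largest ideal in its kernel is $\{q:q(B)=0\}$. This determines $B$ up to similarity, hence $\Md_\lambda$, hence $\lambda$ by \eqref{noniso}.

2) Let $E$ be the span of the components of $\Psi$. It is invariant under the $\ell_j^*$, so the spaces $\ell_wE$ span a subrepresentation. An operator $C$ in the commutant of this subrepresentation is determined by its compression to $E$. Indeed, each $\ip{C\ell_we}{\ell_{w'}e'}$ with $e,e'\in E$ is zero or reduces to some $\ip{Ce_1}{e_2}$ with $e_1,e_2\in E$. So the commutant is finite-dimensional.

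3) The mixed Gram matrix of two $B$-vectors is fixed by $Z\mapsto\sum B_jZB_j^*$, so it lies in a one-dimensional space. If it vanishes, the computation in 2) shows that the two vectors generate orthogonal subrepresentations. Thus the $B$-vectors form a space of dimension at most one, and so do the $B^*$-vectors. The map $\Psi\mapsto\Phi$ now shows that $k:=\dim E_\lambda\le2$.

Let $E$ be the span of the components of all $\Psi\in\ker L_B$ and of the corresponding $\Phi$. Then $\ell_j^*E\subset E$ and $E\subset\sum\ell_jE$. Write a basis of $E$ as a column $\Xi\in\KK^e$, so that $\Xi=D\ell\,\Xi$ for a tuple $D$. For a suitable basis, $D$ is block triangular with diagonal blocks $B$ or $B^*$. Hence $L_D$ is full.

We claim that the map $\Md(L_D)\to\KK$ defined by $\Xi$ is injective. No non-zero row vector is annihilated by all the $D_j$, because the components of $\Xi$ are independent. So multiplication by $L_D$ raises the degree of a row by exactly one. The rows of degree at most $m$ therefore span a subspace of $\Md(L_D)$ of dimension at most $en^m$. Its image in $\KK$ is $\sum_{|w|\le m}\ell_wE$, which has dimension at least $en^m$. This proves the claim.

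A basis $\psi_1,\dots,\psi_k$ of $E_\lambda$ thus defines a homomorphism of torsion modules $\Md_\lambda^k\to\Md(L_D)$. If its kernel were non-zero, it would contain a copy of the simple object $\Md_\lambda$, embedded by $k$ scalars. This would give a linear relation between the $\psi_i$. So the homomorphism is injective. Finally, the polynomials of degree less than $\deg P$ embed in $\Md_\lambda$. \QED

\hd{3.5 Proof of Theorem 3.1.} Take $\Sigma$ from Lemma 3.3, and suppose that ii) fails. The positive element $T+\phi(a_1)\phi(a_2)$ belongs to $\T\otimes_{\min}\T^{op}$. So it annihilates a unit vector $\omega$ in an irreducible representation $\HH$ of this algebra. Then
\begin{equation}\label{grad0}
(\partial_jP)^*\omega=0\qquad(1\le j\le n).
\end{equation}
Since $a_1-a_2=\sum_j(x_j\otimes1-1\otimes x_j)(\partial_jP)^*$, we get $a_1\omega=a_2\omega$. Let $\sigma$ be the spectral measure of $a_2$ in $\omega$. It is carried by the zeros of $\phi$, so $\sigma(\Sigma)=0$.

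We first show that $\sigma$ is a point mass. Let $\pi$ be the action of $\T\otimes1$, which is a factor representation. It commutes with $a_2$, and we disintegrate it accordingly as $\pi=\int^\oplus\pi_\lambda$. For $\sigma$-almost every $\lambda$, the component $\omega_\lambda$ is an eigenvector of $\pi_\lambda(a)$ with eigenvalue $\lambda$.

For $b\in\T$ we have $\Theta(b)\ell_j=\ell_jb$ and $\ell_j^*\Theta(b)=b\ell_j^*$. So a weak cluster point of the Ces\`aro means of $\pi(\Theta^i(b))$ is central, and hence is a scalar $\gamma(b)$. Some sequence of convex combinations of the $\pi(\Theta^i(b))$ converges strongly to $\gamma(b)$. Along a subsequence, it converges strongly in almost every fibre.

Apply this to the countably many elements $b=\ell_w^*$. For $\sigma$-almost every $\lambda$, the state given by Lemma 3.4.1 for $\pi_\lambda$ satisfies $\varphi(\ell_w^*)=\gamma(\ell_w^*)$ for all $w$. These values determine $\lambda$. Hence $\sigma$ is a point mass, at some $\lambda\notin\Sigma$.

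Now $\omega$ is an eigenvector of $\pi(a)$, so by Lemma 3.4.2 the factor $\pi(\T)''$ is of type I. Hence $\HH=\KK\otimes\overline{\KK'}$, for irreducible representations $\KK,\KK'$ of $\T$. The vector $\omega$ lies in the tensor product of the two $\lambda$-eigenspaces. Some $\partial_jP$ is non-zero, and both its legs have degree less than $\deg P$. Lemma 3.4.3, applied to $\KK$ and to $\KK'$, gives $(\partial_jP)^*\omega\ne0$. This contradicts \eqref{grad0}. \QED

\section{Automorphisms which fix the polynomial}

\hd{4.1 Notations.} A bounded open set $U\subset\R$ is \emph{admissible} if its closure does not meet $\Sigma$. We put
\[
p_U=1_U(a),\qquad A_U=\{f(a):f\in C_c^\infty(U)\}.
\]
A function $\kappa$ of two variables is identified with $\kappa(a_1,a_2)$. For $y\in L^2(M)$, the vector $\kappa\#y$ is defined by the joint functional calculus of the left and right multiplications by $a$. If $f^{[1]}$ denotes the divided difference of $f$, then $\delta(f(a))=f^{[1]}\delta(a)$ for every smooth derivation $\delta$.

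Let $U$ be admissible, and choose a smooth $\phi\ge0$ whose zero set is $\overline U$. By Theorem 3.1, the element $R=(T+\phi(a_1)\phi(a_2))^{-1}$ exists. It is smooth and real. Let $\nu$ be the real derivation with coefficients $(\partial_jP)^*R$. Then $\nu(a)=1-\phi(a_1)\phi(a_2)R$, and so
\begin{equation}\label{normal}
\nu(f(a))=f^{[1]}\qquad\text{for }f\in C_c^\infty(U).
\end{equation}
We call $\nu$ the \emph{normal derivation} of $U$, and put $\xi_\nu=\dv\nu$.

Expand $\kappa\in C_c^\infty(U\times U)$ in products of functions from $C_c^\infty(U)$. Then \eqref{voi} and \eqref{normal} give
\begin{equation}\label{divk}
\dv(\nu\kappa)=\check\kappa\#\xi_\nu-h_\kappa(a),\qquad
h_\kappa(t)=\int\frac{2\kappa(t,t)-\kappa(t',t)-\kappa(t,t')}{t-t'}\,d\mu(t'),
\end{equation}
where $\check\kappa(t,t')=\kappa(t',t)$.

Fix an even smooth function $\chi:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$. For a real $g\in C_c^\infty(U)$, put
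\[
k_\rho(t,t')=\chi\big((t-t')/\rho\big)\,g(t)g(t').
\]
Since $\mu$ has no atoms, $\|k_\rho\|_2\to0$ as $\rho\to0$.

\hd{4.2 Lemma.} {\it For every $\Gamma\in\B$ we have $\nu k_\rho\Gamma\to0$ as $\rho\to0$, in the sense of 2.2. Moreover, $p_UE_{A'\cap M}(\xi_\nu)\in A$.}

\hd{Proof.} The coefficients clearly tend to zero, so we consider the divergence. Let first $\Gamma=1$. The density of $\mu$ is smooth on $U$ and $\chi$ is even, so $h_{k_\rho}$ converges uniformly to a function $h$. By \eqref{divk} and the spectral theorem,
\[
\dv(\nu k_\rho)\longrightarrow g(a)^2E_{A'\cap M}(\xi_\nu)-h(a)\qquad\text{in }L^2 .
\]
On the other hand, $\tau(y\dv(\nu k_\rho))=(\tau\otimes\tau)(\nu(y)k_\rho)\to0$ for every polynomial $y$. So the limit is zero. As $g$ is arbitrary, this also proves the last assertion.

For polynomial $\Gamma$, the claim follows by applying \eqref{voi} to $\nu k_\rho$.

To pass to smooth $\Gamma$ it suffices, by \eqref{band} and \eqref{div}, to bound $\|N^{1/2}k_\rho\|_2$ uniformly in $\rho$. The chain rule gives
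\[
\|N^{1/2}k_\rho\|_2^2\le C\iiint\Big|\frac{k_\rho(t,t'')-k_\rho(t',t'')}{t-t'}\Big|^2d\mu(t)\,d\mu(t')\,d\mu(t'').
\]
For fixed $t''$, the function $k_\rho(\cdot,t'')$ is bounded and $C/\rho$-Lipschitz, and it is supported in an interval of length $2\rho$. The density of $\mu$ is bounded on $U$. So the integral over $t$ and $t'$ is bounded independently of $\rho$. \QED

\medskip
The lemma allows us to remove, at negligible cost, the part of $\delta(a)$ which lies near the diagonal. What remains is a commutator.

\hd{4.3 Lemma.} {\it Let $\delta$ be a real smooth derivation and let $U'$ be admissible. There are real smooth derivations $\delta_\rho\to\delta$, and elements $K_\rho=-K_\rho^\dagger\in\B$, such that $\delta_\rho=\ad_{K_\rho}$ on $A_{U'}$.

If $\delta=\ad_K$ on $A_U$ for an open set $U\subset U'$ and some $K\in\B$, then also $\|(1\otimes p_U)(K_\rho-K)\|_2\to0$.}

\hd{Proof.} Choose an admissible $U''\supset\overline{U'}$, with normal derivation $\nu$. Choose real $g_0,g\in C_c^\infty(U'')$ with $g_0=1$ on $U'$ and $g=1$ near the support of $g_0$. Put $\psi(t,t')=1-(1-g_0(t))(1-g_0(t'))$. The function $\psi(1-k_\rho)$ vanishes near the diagonal, so we can define
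\begin{equation}\label{corr}
\delta_\rho=\delta-\nu k_\rho\,\delta(a),\qquad K_\rho=\frac{\psi\,(1-k_\rho)}{a_1-a_2}\,\delta(a).
\end{equation}
Lemma 4.2 gives $\delta_\rho\to\delta$. For $f\in C_c^\infty(U')$ we have $f^{[1]}\psi=f^{[1]}$, and therefore
\[
\delta_\rho(f(a))=f^{[1]}(1-k_\rho)\delta(a)=\ad_{K_\rho}(f(a)).
\]

Under the last hypothesis, $f^{[1]}\big(\delta(a)-(a_1-a_2)K\big)=0$ for all $f\in C_c^\infty(U)$. These functions $f^{[1]}$ have no common zero in $\R\times U$. Hence $(1\otimes p_U)\delta(a)=(1\otimes p_U)(a_1-a_2)K$. It follows that $(1\otimes p_U)(K_\rho-K)=-(1\otimes p_U)k_\rho K$, which tends to zero in $L^2$. \QED

\hd{4.4 Definition.} Let $M'$ be the free product of $M$ with finitely many semicircular elements, and let $U$ be admissible, possibly empty. We denote by $\G_U$ the set of limits of sequences $\theta_k\in\mathrm{Aut}(M')$ such that
\[
\theta_k|_A=\Ad u_k|_A\quad\text{for unitaries }u_k\in M'\text{ with }\|(u_k-1)p_U\|_2\to0 .
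\]
This set is closed under composition, because $\theta_k(u_k')u_kp_U=\theta_k(u_k'p_U)u_k$. It is also stable under conjugation by automorphisms which fix $A$.

If $\theta\in\G_U$, then the automorphisms $\theta_k'=\Ad u_k^*\circ\theta_k$ fix $A$, and
\begin{equation}\label{close}
\limsup_k\|\theta_k'(y)-\theta(y)\|_2\le4\|y\|\,(1-\mu(U))^{1/2}\qquad(y\in M').
\end{equation}

\hd{4.5 Theorem.} {\it Let $U$ be admissible, and let $\delta$ be a real smooth derivation which vanishes on $A_U$. Then the flow of $\delta$ lies in $\G_U$. In particular, every flow lies in $\G_\emptyset$.}

\hd{Proof.} Consider first a real derivation which equals $\ad_K$ on $A_U$, with $K^\dagger=-K$. Let $\theta_t$ be its flow. The element $b=K\#s$ is skew-adjoint, and $Vy=[y,b]$ for $y\in A_U$. Define unitaries $u_t$ by $\dot u_t=-\theta_t(b)u_t$ and $u_0=1$. Differentiation shows that $\theta_t=\Ad u_t$ on $A_U$, hence on $Ap_U$.

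Apply Lemma 4.3 to this derivation and to an admissible $U'\supset U$. Let $\theta^\rho_t$, $b_\rho$, $u^\rho_t$ be the corresponding objects. Since $u_t^\rho p_U=\theta_t^\rho(p_U)u_t^\rho$, we have
\[
\frac d{dt}\big(u_t^*u_t^\rho p_U\big)=u_t^*\big(\theta_t(b)-\theta_t^\rho(b)\big)u_t^\rho p_U+u_t^*\,\theta_t^\rho\big((b-b_\rho)p_U\big)u_t^\rho .
\]
As $\rho\to0$, the first term tends to zero in $L^2$ by Proposition 2.3. The second has norm $\|(1\otimes p_U)(K-K_\rho)\|_2$, which also tends to zero. Thus
\[
\theta_t^\rho\to\theta_t,\qquad\|(u_t^\rho-u_t)p_U\|_2\to0 .
\]

Now fix $t$ and $\ee>0$. Choose admissible sets $U=U_0\subset U_1\subset\cdots$ with $\mu(U_k)\to1$. Start from $\delta$ and $K=0$, and repeat the preceding step. We obtain automorphisms $\theta^{(k)}$ and unitaries $u^{(k)}$, with $\theta^{(0)}=e^{tV}$ and $u^{(0)}=1$, such that $\theta^{(k)}=\Ad u^{(k)}$ on $Ap_{U_k}$. We can arrange that $\theta^{(k+1)}$ is within $2^{-k}\ee$ of $\theta^{(k)}$ in a complete metric on $\mathrm{Aut}(M_s)$, and that
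\[
\|(u^{(k+1)}-u^{(k)})p_{U_k}\|_2\le2^{-k}\ee .
\]
Then $\theta^{(k)}$ converges to an automorphism $\theta$ within $2\ee$ of $e^{tV}$. Since $p_{U_k}\uparrow1$, the unitaries $u^{(k)}$ converge in $L^2$ to a unitary $u$. We have $\theta=\Ad u$ on $A$, and $\|(u-1)p_U\|_2\le2\ee$. \QED

\section{Splitting off the polynomial after adding variables}

Let $s_1,s_2,\dots$ be further free standard semicircular elements, and put
\[
\widetilde M=M*W^*(s_1,s_2,\dots),\qquad\widetilde A=A*W^*(s_1,s_2,\dots)\subset\widetilde M .
\]

\hd{5.1 Theorem.} {\it There is an isomorphism $\widetilde A\to\widetilde M$ which fixes $A$.}

\medskip
We use the following criterion; compare \cite{S2}, Proposition 1.

\hd{5.2 Lemma.} {\it Let $A\subset B\subset\widetilde M$ be von Neumann algebras. Suppose that for every $y\in\widetilde M$, every finite set $S\subset B$ and every $\ee>0$, there is an automorphism $\theta$ of $\widetilde M$ fixing $A$ such that
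\[
\max_{b\in S}\|\theta(b)-b\|_2<\ee,\qquad\dist(\theta(y),B)<\ee .
\]
Then there is an isomorphism $B\to\widetilde M$ which fixes $A$.}

\hd{Proof.} The trace-preserving embeddings $B\to\widetilde M$ form a complete metric space. Let $Z$ be the closure in it of the restrictions of the automorphisms fixing $A$. For given $y$ and $\ee$, the set of $\iota\in Z$ with $\dist(y,\iota(B))<\ee$ is open.

This set is also dense. Given an automorphism $\theta_0$ fixing $A$, apply the hypothesis to $\theta_0^{-1}(y)$. Then $\theta_0\theta^{-1}|_B$ belongs to the set and is close to $\theta_0|_B$. By Baire's theorem, some $\iota\in Z$ has dense range. This $\iota$ is onto. \QED

\medskip
The next lemma moves the $x_j$ into $\widetilde A$, up to a block diagonal unitary over which we have no control. The lemma after it provides a Haar unitary which will absorb this error.

\hd{5.3 Lemma.} {\it Let $M'=M*W^*(s_1,\dots,s_n)$, let $D\subset A$ be finite-dimensional, and let $\ee>0$. There are an automorphism $\theta$ of $M'$ fixing $A$, a unitary $u\in D'\cap M'$, and elements $z_j\in W^*(A,s_1,\dots,s_n)$, such that $\|\theta(x_j)-uz_ju^*\|_2<\ee$ for all $j$.}

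\hd{Proof.} The flow of $\partial_j$, with auxiliary variable $s_j$, rotates $x_j$ into $s_j$. By Theorem 4.5, the composition of these $n$ rotations lies in $\G_\emptyset$. So there are $\theta$ fixing $A$ and a unitary $w\in M'$ such that $\theta(x_j)$ is as close as we wish to $ws_jw^*$, for all $j$.

Put $a'=P(s_1,\dots,s_n)$. Then $a=\theta(a)$ is close to $wa'w^*$, and both have distribution $\mu$. Let $p_i$ be the minimal projections of $D$, and let $q_i$ be the corresponding spectral projections of $a'$. Then $wq_iw^*$ is close to $p_i$.

Choose a unitary $w_0$ in the factor $W^*(A,s_1,\dots,s_n)$ with $w_0q_iw_0^*=p_i$ for all $i$. Then $ww_0^*$ almost commutes with $D$, so it is close to a unitary $u\in D'\cap M'$. Put $z_j=w_0s_jw_0^*$. \QED

\medskip
For a finite-dimensional unital $D\subset A$ with minimal projections $p_i$, put
\[
H_D=\sum_i\tau(p_i)^{-1/2}p_isp_i .
\]
This is a standard semicircular element which commutes with $D$.

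\hd{5.4 Lemma.} {\it For every $\ee>0$ there are a finite-dimensional $D\subset A$, a Haar unitary $v$ generating $W^*(H_D)$, and an automorphism $\theta$ of $M_s$ fixing $A$, such that $\|\theta(x_j)-vx_jv^*\|_2<\ee$ for all $j$.}

\hd{Proof.} For large $t$, the distribution of $e^{-itH_D}$ is close to uniform. Partition the circle into short arcs, and map the preimage of each arc bijectively, and almost measure-preservingly, onto that arc. After a small adjustment this shows that $e^{-itH_D}$ is within $\ee/20$ of a Haar unitary $v$ which generates $W^*(H_D)$. We fix such a $t$. It does not depend on $D$.

Choose an admissible set $U$ which is a finite union of intervals, on which the density of $\mu$ is bounded below, and with $1-\mu(U)$ very small. Let $\nu$ be its normal derivation. Cut $U$ into intervals $I_1,\dots,I_m$ of length at most $\rho$. Let $D$ be spanned by the projections $p_i=1_{I_i}(a)$ and $1-p_U$. Choose $f_i\in C_c^\infty(I_i)$ with $0\le f_i\le1$, and put
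\[
\zeta=\sum_i\mu(I_i)^{-1/2}f_i(a)\otimes f_i(a),\qquad H=\zeta\#s .
\]
By taking $1-\mu(U)$ small and the $f_i$ close to $1_{I_i}$, we can make $t\|H-H_D\|_2$ as small as we wish.

With $K=\sqrt{-1}\,\zeta$ and $\kappa=(a_1-a_2)K$, consider
\[
\delta=\ad_K-\nu\kappa .
\]
This derivation is real, and it vanishes on $A_U$ by \eqref{normal}. Since $\zeta$ is symmetric, $\dv\ad_K=0$. Since $\kappa$ is antisymmetric, \eqref{divk} gives $\dv\delta=\kappa\#\xi_\nu=\kappa\#\xi^\circ$, where $\xi^\circ=\xi_\nu-E_A\xi_\nu$.

The field $V$ of $\delta$ vanishes on the $f_i(a)$, so $VH=-(\zeta\kappa)\#\xi^\circ$. The function $\zeta\kappa$ is supported in $\bigcup I_i\times I_i$. It is bounded by $\max_i|I_i|/\mu(I_i)\le C$, where $C$ does not depend on $\rho$. Hence
\[
\|VH\|_2\le C\,\Big\|\sum_ip_i\xi^\circ p_i\Big\|_2 .
\]
As $\rho\to0$, the upper limit of the right-hand side is at most $C\|p_UE_{A'\cap M}(\xi^\circ)\|_2$. This is zero by Lemma 4.2.

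Since $\|\zeta\|_2\le1$, we also have $Vx_j=-i[H,x_j]+r_j$ with $\|r_j\|_2\le C\rho$. Differentiating $e^{itH}\,e^{tV}(x_j)\,e^{-itH}$ with respect to $t$, we get
\[
\|e^{tV}(x_j)-e^{-itH}x_je^{itH}\|_2\le2t^2\|VH\|_2+Ct\rho .
\]
This is small for small $\rho$, uniformly in the choice of the $f_i$. Finally, Theorem 4.5 and \eqref{close} replace $e^{tV}$ by an automorphism which fixes $A$. \QED

\hd{5.5 Proof of Theorem 5.1.} We verify Lemma 5.2 for $B=\widetilde A$. By polynomial approximation, it suffices to find, for given $m$ and $\ee$, an automorphism which fixes $A$ and $s_1,\dots,s_m$ and which moves every $x_j$ to within $2\ee$ of $\widetilde A$. We use only added variables of index greater than $m$. After renaming them, we work in $M'*W^*(s)$, where $M'=M*W^*(s_1,\dots,s_n)$.

Let $D$, $v$, $\theta_1$ be given by Lemma 5.4. For this $D$, let $\theta_0$, $u$, $z_j$ be given by Lemma 5.3. Since $\theta_0$ fixes $A$ and $s$, it fixes $v$. Hence
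\[
\|\theta_0\theta_1(x_j)-vuz_ju^*v^*\|_2<2\ee .
\]

Put $s'=s-\sum_ip_isp_i$ and $M''=W^*(M',s')$. The pair $(H_D,s')$ is an $M'$-valued semicircular system. Its mixed covariance is zero, and the covariance of $H_D$ is $E_D$. Therefore \cite{S1}
\[
M'*W^*(s)=M''*_D\big(D\otimes W^*(v)\big).
\]
The element $vu^*$ is again a Haar unitary which commutes with $D$ and is free from $M''$ over $D$. So there is an automorphism $\theta_2$ which fixes $M''$ and maps $v$ to $vu^*$. Then $\theta_2\theta_0\theta_1$ fixes $A$, and it maps $x_j$ to within $2\ee$ of $vz_jv^*\in\widetilde A$. \QED

\section{Removing the added variables}

\hd{6.1 Theorem.} {\it There is an isomorphism $M\to\widetilde M$ which fixes $A$.}

\medskip
We need derivations which are small on the generators but have divergence of size one. They come from long words.

\hd{6.2 Lemma.} {\it There are constants $c,C>0$ with the following property. For every $d\ge1$ there are a smooth unitary $w\in M$, and a real polynomial $Z\in\B$ of degree at most $Cd$, such that}
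\[
\|Z\|\le C,\qquad\max_j\|\partial_jw\|_2\le C\sqrt d,\qquad|(\tau\otimes\tau)((\partial_1w)Z)|\ge c\sqrt d .
\]

\hd{Proof.} Let $t_0$ be a zero of the function $\tau(e^{itx_1})=J_1(2t)/t$; its zeros are simple. Put $u=e^{it_0x_1}$ and $v=e^{it_0x_2}$. Then
\[
\tau(u)=\tau(v^{\pm1})=0,\qquad(\tau\otimes\tau)(\partial_1u)=\tau(x_1u)\ne0,\qquad\beta:=|\tau(v^2)|<1 .
\]
For signs $\epsilon_0,\dots,\epsilon_d$, put $w=v^{\epsilon_0}uv^{\epsilon_1}\cdots uv^{\epsilon_d}$. Write $w=b_kuc_k$ at the $k$-th occurrence of $u$. Then
\[
\partial_1w=\sum_{k=1}^d(b_k\otimes c_k)\,\partial_1u .\qquad\text{Put}\quad Z_0=d^{-1/2}\sum_{k=1}^db_k\otimes c_k .
\]
In both sums, the first leg of the $k$-th term is spanned by reduced words with exactly $k$ letters from $W^*(x_2)$. These subspaces are mutually orthogonal and invariant under $N$. The same argument applies to $\partial_2w$, and to the derivatives of $b_k$ and $c_k$. We obtain
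\[
\|\partial_jw\|_2\le C\sqrt d,\qquad\|N^{1/2}Z_0\|_2\le C\sqrt d,\qquad\ip{\partial_1w}{Z_0}=\sqrt d\,\tau(x_1u).
\]

Next we choose the signs. We have
\[
\|Z_0\|_4^4\le d^{-2}\sum_{k,l,k',l'}|\tau(b_k^*b_l\,b_{k'}^*b_{l'})| .
\]
For $k<l$, the element $b_k^*b_l$ is the reduced word $uv^{\epsilon_k}\cdots uv^{\epsilon_{l-1}}$. So a term of the sum vanishes unless $l-k=k'-l'$. The terms with $k=l$, or with $k=l'$, number at most $2d^2$. Every other term compares two different strings of $m=|l-k|$ consecutive signs, and it equals $\beta$ raised to the number of disagreements. For independent random signs, its expectation is $((1+\beta)/2)^m$. Summing over $m$, we see that the signs can be chosen with $\|Z_0\|_4\le C$.

Let $L$ be a large constant, and put $Z_1=Z_0\,1_{[0,L]}(|Z_0|)$. Then $\|Z_1\|\le L$ and $\|Z_1-Z_0\|_2\le C/L$. Choose $\phi\in C_c^\infty(\R)$ with $0\le\phi\le1$ and $\phi=1$ on $[0,1]$. Let $Z_2$ be obtained by applying the multiplier $\phi(N/Ld)$ to both legs of $Z_1$.

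These multipliers are completely bounded, uniformly in $d$. Indeed, for $|z|<1$ the multiplier $z^N$ has completely bounded norm at most $|1-z^2|/(1-|z|^2)$ (\cite{HR}, Theorem 3.5). For $z=e^{-(1+i\omega)/Ld}$ this is $O(1+|\omega|)$, and we integrate against the Fourier transform of $e^t\phi(t)$.

So $Z_2$ is a polynomial of degree $O(Ld)$ and norm $O(L)$, with $\|Z_2-Z_0\|_2\le C/\sqrt L$. For $L$ large enough, $|\ip{\partial_1w}{Z_2}|\ge\frac12\sqrt d\,|\tau(x_1u)|$. Take for $Z$ the real or the imaginary part of $Z_2^*$ with respect to $\dagger$. \QED

\hd{6.3 Lemma.} {\it Let $U$ be admissible. For large $d$ there are real smooth derivations $\delta_d$ which vanish on $A_U$, and whose fields $V_d$ satisfy}
\[
\|V_dx_j\|_2\to0,\qquad\|V_ds\|_2=1,\qquad\|V_d^2s\|_2+\|V_d^3s\|_2\le C .
\]

\hd{Proof.} Apply the construction \eqref{corr}, with $U'=U$, to $\delta=d^{-1/2}\partial_1Z$. Put $\delta_d=\delta_\rho-\ad_{K_\rho}$. This derivation vanishes on $A_U$. Its coefficients have the form $d^{-1/2}\Pi_jZ$, where $\Pi_j\in\B$ depends on $\rho$ but not on $d$. In particular, $\|V_dx_j\|_2\to0$.

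We test the divergence against $w$. By \eqref{div} and Lemma 6.2,
\[
\|\dv\delta_d\|_2\ge|(\tau\otimes\tau)(\delta_dw)|\ge c-C\|k_\rho\|_2-2\|K_\rho\|_2 ,
\]
where $C$ depends on neither $\rho$ nor $d$. Fix $\rho$ so that $C\|k_\rho\|_2\le c/3$. For this $\rho$ we have $\|K_\rho\|_2=O(d^{-1/2})$. Hence $\|\dv\delta_d\|_2\ge c/3$ for large $d$.

Let $N_x$ and $N_s$ count the letters $x_j$ and $s$ in the Fock space of $M_s$. On this space and on its tensor square, put
\[
\|y\|_{(m)}=\|(1+N_s+N_x/d)^my\|_2 .
\]
Each of the operators $\partial_s$, $\partial_s^*$, $d^{-1/2}\partial_j$, $d^{-1/2}\partial_j^*$ is bounded from $\|\cdot\|_{(m+1/2)}$ to $\|\cdot\|_{(m)}$, uniformly in $d$. Multiplication by $\Pi_jZ$, or by its adjoint, commutes with $N_s$. By the argument for \eqref{band}, it is uniformly bounded in each of these norms. Now \eqref{form} gives $\|V_dy\|_{(m)}\le C_m\|y\|_{(m+1)}$, uniformly in $d$. This bounds $V_ds$, $V_d^2s$ and $V_d^3s$. It remains to divide $\delta_d$ by $\|\dv\delta_d\|_2$. \QED

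\hd{6.4 Proposition.} {\it For every $\ee>0$ there is an automorphism $\theta$ of $M_s$ which fixes $A$ and satisfies $\max_j\|\theta(x_j)-x_j\|_2<\ee$ and $\dist(\theta(s),M)<\ee$.}

\hd{Proof.} Choose an admissible $U$ with $1-\mu(U)$ small. By \eqref{close}, it suffices to find such an automorphism in $\G_U$.

Take $\delta_d$ from Lemma 6.3, and put $\xi_d=\dv\delta_d$ and $\Gamma_d=\delta_d(\xi_d)$. Thus $V_ds=-\xi_d$ and $V_d\xi_d=\Gamma_d\#s$. By \eqref{div}, $\xi_d\to0$ weakly and $(\tau\otimes\tau)(\Gamma_d)=1$. Passing to a subsequence, we may assume that $\Gamma_d$ converges weakly in $L^2$. For each $t$, the flow $e^{tV_d}$ tends to the identity on $M$.

Let $h_j$ be a Haar unitary generating $W^*(x_j)$, and put $g=h_1^lh_2^l$. As $l\to\infty$, $\Ad g$ tends weakly to $\tau(\cdot)1$ on $L^2(M)$. Let $\alpha$ be the automorphism which fixes $M$ and maps $s$ to $gsg^*$. For small $t>0$ put
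\[
\vartheta=\alpha^{-1}e^{tV_d}\alpha,\qquad\xi'=g\xi_dg^*,\qquad\Gamma'=(\Ad g\otimes\Ad g)(\Gamma_d).
\]
Then $\vartheta\in\G_U$, by Theorem 4.5. Taylor's formula and Lemma 6.3 give
\[
\vartheta^{-1}(s)=s+t\xi'-\tfrac12t^2\,\Gamma'\#s+O(t^3)+o(1),\qquad
\vartheta^{-1}(\xi')=\xi'-t\,\Gamma'\#s+O(t^2)+o(1).
\]
Here the $O$-terms are bounded in $L^2$, with constants independent of $l$ and $d$. The $o(1)$-terms come from replacing $e^{-tV_d}(g)$ by $g$, and they tend to zero in $L^1$ as $d\to\infty$.

Let $y\in M_s$ be any standard semicircular element, and put $\gamma=\ip ys$. Choose $l$ large and then $d$ large. In this way $\ip y{\Gamma'\#s}$ is as close to $\gamma$ as we wish, and $\ip y{\xi'}$ is as small as we wish. Hence
\[
\ip{\vartheta(y)}s=(1-\tfrac12t^2)\gamma+O(t^3),\qquad\ip{\vartheta(y)}{\xi'}=-t\gamma+O(t^2).
\]
As $d\to\infty$, the number $\ip{\vartheta(y)}{E_My}$ tends to $\|E_My\|_2^2$, and the unit vector $\xi'\in M$ becomes orthogonal to $E_My$. Bessel's inequality therefore gives
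\[
\|E_M\vartheta(y)\|_2^2\ge\|E_My\|_2^2+t^2\gamma^2-O(t^3).
\]
The constants do not depend on $y$, and $\vartheta$ can be taken arbitrarily close to the identity on the $x_j$.

Start with $y=s$, and repeat this step $\lceil t^{-5/2}\rceil$ times. The quantity $\|E_My\|_2^2+\ip ys^2$ is initially $1$, and it decreases by at most $O(t^3)$ in each step. At the end we have $\ip ys=O(t)$, and so $\|E_My\|_2^2\ge1-O(t^{1/2})$. For small $t$, the composition of the steps is the required element of $\G_U$. \QED

\hd{6.5 Proof of Theorem 6.1.} We verify Lemma 5.2 for $B=M$. By polynomial approximation, it suffices to move $s_1,\dots,s_m$ close to $M$ while moving the $x_j$ very little. Apply Proposition 6.4 successively to $s_1,\dots,s_m$, obtaining $\theta_1,\dots,\theta_m$. Each $\theta_k$ fixes the $s_i$ with $i\ne k$. Choose $\theta_k$ so close to the identity on $M$ that it also almost fixes $E_M\theta_i(s_i)$ for $i<k$. Then $\theta_m\cdots\theta_1$ has the required properties. \QED

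\section{Proof of the main theorem}

\hd{7.1 Proof of Theorem 1.2 (non-composite case).} Theorems 5.1 and 6.1 give an isomorphism $A*L(\mathbb F_\infty)\to M$ which fixes $A$. So $M=A*Q$ with $Q\cong L(\mathbb F_\infty)$. The same result for the polynomial $x_1$ gives $M=W^*(x_1)*Q_1$ with $Q_1\cong L(\mathbb F_\infty)$.

Since $\mu$ has no atoms, $a=f(y_1)$ for a standard semicircular generator $y_1$ of $A$ and a strictly increasing function $f$. Take the free product of the isomorphism $x_1\mapsto y_1$ with any isomorphism $Q_1\to Q$. This is an automorphism $\theta$ of $M$ with $\theta(x_1)=y_1$. Put $y_j=\theta(x_j)$. \QED

\hd{7.2 Proof of Theorem 1.2 (general case).} By Bergman's theorem \cite{Be}, the centralizer of a non-constant $P$ in $F$ is a polynomial ring $\C[P_0]$. It is closed under the involution, so $P_0$ can be chosen selfadjoint. If $P_0=h(R)$, then $R$ commutes with $P$, and so $R\in\C[P_0]$. This forces $\deg h=1$. Thus $P$ is a polynomial in the non-composite $P_0$, to which 7.1 applies. \QED

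\hd{7.3 Proof of Corollaries 1.3 and 1.5.} In 7.1 the function $f$ depends only on the distribution of $P(x)$. So two non-composite polynomials with the same distribution are both conjugate to $f(x_1)$. Conversely, automorphisms of $M$ preserve the trace. This proves Corollary 1.3.

For Corollary 1.5, recall that a diffuse subalgebra of one factor of a free product has its relative commutant inside that factor \cite{P}. The algebra $A$ is diffuse, and by Theorem 1.2 it is contained in the abelian free factor $W^*(y_1)$. Hence $A'\cap M=W^*(y_1)$, which proves 1).

If $A$ is maximal abelian, it equals $W^*(y_1)$ and is freely complemented. In that case
\[
M*_AM=A*L(\mathbb F_{n-1})*L(\mathbb F_{n-1})\cong L(\mathbb F_{2n-1}).
\]
Conversely, if $A$ is freely complemented, the fact just recalled gives $A'\cap M=A$. \QED

\end{document}
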